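\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Mt}{\tilde{M}}
\newcommand{\eval}{\mathrm{ev}}
\newcommand{\PSS}{\mathrm{PSS}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Novikov homology, fibrations over the circle\\ and symplectic isotopies of arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
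\maketitle

\begin{abstract}
On a closed symplectic manifold, a closed $1$-form without zeros generates
symplectic isotopies without fixed points. We prove converse statements that hold
on every closed symplectic manifold and for a flux of any size. If a symplectic
isotopy has no contractible closed orbit, the Novikov homology of its flux, taken on
the universal cover, vanishes modulo every prime. In particular the Novikov
fundamental group is trivial, and the fundamental group maps onto $\Z$ with finitely
generated kernel. When the flux is rational, we also show that the associated infinite
cyclic cover has finitely generated integral homology, for all twisted coefficients
of finite rank. Consequently, a closed symplectic manifold of dimension at least $6$
with free abelian fundamental group carries a symplectic isotopy without fixed points
if and only if it fibres over the circle.
\end{abstract}

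\section{Introduction and main statements}

A Hamiltonian diffeomorphism of a closed symplectic manifold always has a fixed
point. The end point of a general symplectic isotopy need not have one: if the manifold
fibres over the circle, it carries a closed $1$-form without zeros, and the
symplectic flow of this form moves every point for small times. The analogue of
Arnold's question for symplectic isotopies is to what extent the absence of fixed
points forces the manifold to look like such a fibration.

L\^e and Ono \cite{LO1} bounded the number of non degenerate fixed points from below
by the Novikov Betti numbers of the flux, under a monotonicity assumption. After
work of Ono \cite{Ono}, they extended this bound to all closed manifolds over
$\mathbb{Q}$, and to weakly monotone ones over any field \cite{LO2}. These are
ranks computed on an abelian cover. They ignore the torsion of Novikov homology, as well as
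the non commutative obstructions to fibring discovered by Sikorav \cite{Sikorav}
and by Bieri, Neumann and Strebel \cite{BNS}. The latter entered Floer theory in the
work of Damian \cite{Damian} and Gadbled \cite{Gadbled} on exact and monotone
Lagrangians in cotangent bundles. For closed manifolds, the closest result to ours
is due to Barraud and Gadbled \cite{BG}: on a \emph{monotone} manifold, a symplectic isotopy
with \emph{small} flux has a fixed point as soon as the Novikov fundamental group
\cite{BGGL} of its flux is non trivial.

\medskip

We remove both assumptions from this fixed point theorem, and extend it from degree $1$ to all degrees.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with
fundamental group $\pi$ and universal cover $\Mt$. Let $(\phi_t)_{t\in[0,1]}$ be a
symplectic isotopy starting at the identity, generated by vector fields $X_t$. Its
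flux is the class $[\alpha]$ of $\int_0^1\omega(\cdot,X_t)\,dt$; the sign convention
plays no role below. A \emph{contractible orbit} is a null-homotopic loop
of the form $t\mapsto\phi_t(x)$, where $\phi_1(x)=x$.

Pick a closed form $\alpha$ in the flux class and a primitive $f:\Mt\to\R$, whose values we call
heights. Triangulate $M$. For $\K=\Z$ or $\F_p$, the Novikov--Sikorav homology
$HN_*(\Mt,[\alpha];\K)$ is the homology of the complex of possibly infinite simplicial chains
of $\Mt$, with coefficients in $\K$, that involve finitely many simplices above each height. It vanishes when
$[\alpha]$ contains a form without zeros.

\begin{theorem}\label{thm:A}
Let $(M,\omega)$ be any closed connected symplectic manifold and $(\phi_t)$ a symplectic
isotopy without contractible orbit, of arbitrary flux $[\alpha]$. Then
$$
HN_*(\Mt,\pm[\alpha];\F_p)=0\qquad\text{for every prime }p.
$$
The same holds over $\Z$ if $\omega$ is a K\"ahler form, or if $[\alpha]$ lies in a
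neighbourhood of $0$ that depends only on $(M,\omega)$.
\end{theorem}

In low degrees, this has the following meaning.

\begin{proposition}\label{prop:pi1}
If $(\phi_t)$ has no contractible orbit, the Novikov fundamental group of
$[\alpha]$ is trivial for every integration cover, and $\pm[\alpha]$ belong to the
Bieri--Neumann--Strebel invariant $\Sigma^1(\pi)$. Moreover, $\pi$ admits an
epimorphism onto $\Z$ with finitely generated kernel.
\end{proposition}

\begin{remark}
If $\pi$ has no such epimorphism, as happens for
$\langle a,b\mid bab^{-1}=a^2\rangle$, then \emph{every} element of the identity component
$\mathrm{Symp}_0(M,\omega)$ has a fixed point. For another example, let
$M=U\times\S^1\times Z$, where $U$ is a closed oriented $3$-manifold fibred over the circle and $Z$ is any
closed symplectic manifold, and let the flux be a rational class coming from $U$. Outside
finitely many hyperplanes all its Novikov Betti numbers vanish. Yet the proposition
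and Stallings' fibration theorem give a fixed point unless this class is fibred in $U$.
\end{remark}

Our second theorem deals with integer coefficients. Suppose that the group of
periods of $\alpha$ is infinite cyclic, and let $M_\infty\to M$ be the corresponding
infinite cyclic cover.

\begin{theorem}\label{thm:B}
Let $(M,\omega)$ be any closed connected symplectic manifold and $(\phi_t)$ a symplectic isotopy without
contractible orbit, whose flux has an infinite cyclic group of periods. Let $\V$ be a local system on $M$
of free modules of finite rank over a commutative Noetherian ring $S$. Then
$H_*(M_\infty;\V)$ is a finitely generated $S$-module.
\end{theorem}

For $\V=S=\Z$, this says that the classical Novikov homology of the flux vanishes,
torsion included. For free abelian groups, the theorem answers the question above
completely.

\begin{proposition}\label{prop:fibration}
Suppose that $\dim M\geq6$ and that $\pi$ is free abelian. Then
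$\mathrm{Symp}_0(M,\omega)$ contains a map without fixed points if and only if $M$
fibres smoothly over the circle.
\end{proposition}

The construction used for theorem \ref{thm:B} also removes the last assumption on $M$ from the
inequality of L\^e and Ono.

\begin{proposition}\label{prop:count}
If the contractible orbits of $(\phi_t)$ are non degenerate, their number is at
least the sum of the Novikov Betti numbers of $[\alpha]$ over any field.
\end{proposition}

\begin{remark}
The need for a small flux in \cite{BG} comes from the following competition. A Floer curve of energy $E$
descends by about $E$ on average, but a thin holomorphic piece can carry a given
point of the curve back up by about $\Vert\alpha\Vert E$. We evaluate at $k$ points and take the
mean height. Each thin piece then affects one point only, and the
loss drops to $\Vert\alpha\Vert E/k$. We return from $k$ points to one by Smith theory, with $k$ a large power of $p$.
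Cyclically symmetric evaluation is borrowed from the equivariant pair of pants
product and the quantum Steenrod operations \cite{Seidel,SZ,SW}. To our knowledge it
has not been used before to control the flux.

Theorem \ref{thm:B} is proved independently. We fold the isotopy into a
Hamiltonian one on a large finite cyclic cover, in the way a circle valued Morse function is
classically turned into a real valued one. We then apply the Cayley--Hamilton theorem to the action of a
deck transformation on the Floer complex.
\end{remark}

\begin{remark}
We do not know whether theorem \ref{thm:A} holds over $\Z$ without any assumption. In
general it shows that $HN_*(\Mt,[\alpha];\Z)$ is a rational vector space. We also do
not extend the group of Floer loops of \cite{BG}, only its consequence for fixed
points.

Since $M$ is arbitrary we rely on virtual techniques, through theorems
\ref{thm:charts}, \ref{thm:splitting} and \ref{thm:Floer}. We keep track of two things that their
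original statements omit, namely a relabelling of marked points and a local system. Each is
explained where it is used.
\end{remark}

\subsection{Moduli spaces}\label{sec:moduli}

Fix an $\omega$-compatible almost complex structure $J$ on $M$. Lengths and norms refer to the
metric $\omega(\cdot,J\cdot)$, and $\Vert\cdot\Vert$ without subscript is the supremum norm. The vector field $X_G$ of a function $G$ is given by
$\omega(\cdot,X_G)=dG$. By \cite[lemma 2.1]{LO1}, after a deformation with fixed
ends, the lift of the isotopy to $\Mt$ is generated by
$$
f+H_t,\qquad H\in C^\infty(\S^1\times M),\quad \S^1=\R/\Z.
$$
Such a deformation does not change which fixed points have contractible orbits.

The moduli spaces depend on integers $k\geq1$, $N\geq0$ and on a length $\ell>0$. Let
$R=(N+1)(\ell+2)$, and cut $[0,R]$ into consecutive intervals $I_0,\dots,I_N$ of length
$\ell+2$. Choose smooth functions with values in $[0,1]$ as follows.
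\begin{itemize}
\item $\chi(s)$ equals $1$ on $[0,R]$ and $0$ outside $[-1,R+1]$. It is monotone on the two
remaining intervals, with a profile that does not depend on $R$.
\item $\beta_i(s)$ equals $1$ on the middle subinterval of length $\ell$ of $I_i$ and $0$ outside
$I_i$. It is monotone on the two remaining intervals.
\item $\rho(r)$ vanishes near $r=0$ and equals $1$ for $r\geq(N+1)^{-1/2}$.
\end{itemize}
For $w$ in the unit sphere $\S^{2N+1}\subset\C^{N+1}$, write
$w_i=|w_i|e^{2\pi\sqrt{-1}\theta_i}$ and set
$$
G^w_{s,t}=\chi(s)f+\sum_{i=0}^N\rho(|w_i|)\,\beta_i(s)\,H_{t+\theta_i}.
$$
The vector field $X^w_{s,t}$ of this function descends to $M$. For $\lambda\in[0,1]$, we
consider the equation
\begin{equation}\label{eq:Floer}
\partial_su+J(u)\big(\partial_tu-\lambda X^w_{s,t}(u)\big)=0
\end{equation}
for maps $u$ from $\S^2=(\R\times\S^1)\cup\{\pm\infty\}$ to $M$.

\paragraph{Compactification.}
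The function $G$ is invariant under the circle action
$\theta\cdot(w,s,t)=(e^{2\pi\sqrt{-1}\theta}w,s,t-\theta)$. The quotient
$B=(\S^{2N+1}\times\S^2)/\S^1$ is a holomorphic $\CP^1$-bundle over $\CP^N$. Let $j$ be its complex structure and
$\omega_B$ a K\"ahler form. Extend $dt$ from the fibres to a $1$-form $\vartheta$
on the complement of the two sections $s=\pm\infty$. Then
$\mathcal{X}=X^w_{s,t}\otimes\vartheta$ is a smooth $1$-form on $B$ with values in vector
fields on $M$. As in \cite{Gromov}, define almost complex structures on $B\times M$ by
$$
J_\lambda(b,v)=\big(jb,\ J(v-\lambda\mathcal{X}(b))+\lambda\mathcal{X}(jb)\big).
$$
They are all tamed by $C\omega_B+\omega$ for $C$ large.

Let $\N$ be the compact space of pairs made of a number $\lambda\in[0,1]$ and a stable
$J_\lambda$-holomorphic curve of genus $0$ in the class
$[\text{fibre}\times\text{point}]$, with $2k$ marked points labelled by
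$\Z/k\times\{\pm\}$. The projection to $B$ is holomorphic, so such a curve lies over a single
fibre, which it covers with degree one. It therefore consists of the graph of a solution $u$ of
\eqref{eq:Floer} and of trees of $J$-holomorphic spheres attached to $u$. Its total $\omega$-area is zero.

\paragraph{Position of the marked points.}
For $i\in\Z/k$, let $z_i^-=(-2,\frac ik)$ and $z_i^+=(R+2,\frac ik)$. Let $B^{(2k)}$ be the $2k$-th
fibre power of $B$ over $\CP^N$. We embed $\S^{2N+1}$ in $B^{(2k)}$ by
$w\mapsto([w,z_i^\pm])_{i,\pm}$. The cyclic group $C_k$ acts on $\N$ and on $B^{(2k)}$ by
shifting the index $i$. On $\S^{2N+1}$, this is the free action of the $k$-th roots
of unity. Let
$$
L=\S^{2N+1}/C_k\ \subset\ B^{(2k)}/C_k .
$$
The moduli space we use is the preimage $\M\subset\N/C_k$ of the lens space $L$ under the
map that records the projections to $B$ of the marked points. So an element of $\M$ comes with a parameter $w$, up to $C_k$, and its marked point
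$(i,\pm)$ is either $z_i^\pm$ or a point of the tree attached at $z_i^\pm$. We denote such an element
by $u$ again, and write $\M_\lambda$ for the part of $\M$ over $\lambda$. For $\lambda=0$ all the
components are constant in $M$, so that
$$
\M_0=L\times M .
$$

The domain of $u$ is simply connected, so $u$ lifts to $\Mt$, uniquely up to the action of $\pi$.
Let $x_i^\pm\in\Mt$ be the images of the marked points. Together with $w$, they define a
continuous map
$$
\eval:\M\longrightarrow W=\big(\S^{2N+1}\times(\Mt^{2k}/\pi)\big)/C_k,
$$
where $\pi$ acts diagonally. The \emph{depth} of a point of $W$ is the well defined number
$$
F=\frac1k\sum_if(x_i^-)-\frac1k\sum_if(x_i^+),
$$
and we let $W_a=\{F>a\}$.

\section{Energy/depth estimates}\label{sec:estimates}

In this section and the next one, $(\phi_t)$ has no contractible orbit. This assumption
is used only through the following lemma.

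\begin{lemma}\label{lem:delta}
There is $\delta\in(0,1]$ such that every contractible loop $x:\S^1\to M$ satisfies
$\Vert\dot x-X_t(x)\Vert_{L^2}\geq\delta$.
\end{lemma}

\begin{proof}
A sequence of contractible loops along which this norm tends to $0$ is bounded in $W^{1,2}$. A
subsequence converges uniformly, and its limit is a contractible solution of $\dot x=X_t(x)$.
\end{proof}

\subsection{Average depth estimate}

For $u\in\M_1$, let $E(u)$ be the sum of $\iint|\partial_su|^2dsdt$ and of the areas of
the attached spheres. Consider the annuli $A_-=[-3,0]\times\S^1$ and
$A_+=[R,R+3]\times\S^1$, and the mean heights
$$
m_\pm=\iint_{A_\pm}f(u)\,|\chi'(s)|\,dsdt .
$$

\begin{lemma}\label{lem:average}
Every $u\in\M_1$ satisfies
$$
m_--m_+\geq E(u)-2(N+1)\Vert H\Vert\qquad\text{and}\qquad E(u)\geq\delta^2\ell .
$$
\end{lemma}

\begin{proof}
By \eqref{eq:Floer}, we have
$|\partial_su|^2=\omega(\partial_su,\partial_tu)-dG^w_{s,t}(\partial_su)$. Integrate by parts and
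add the areas of the spheres. Since the total area is zero, we get
$$
E(u)=\iint(\partial_sG^w_{s,t})(u)\,dsdt
=m_--m_++\sum_i\rho(|w_i|)\iint\beta_i'(s)H_{t+\theta_i}(u)\,dsdt .
$$
As $\int|\beta_i'|=2$, this gives the first inequality.

For at least one index $i$ we have $|w_i|\geq(N+1)^{-1/2}$. For $s$ in the middle subinterval of
$I_i$, we then have $X^w_{s,t}=X_{t+\theta_i}$. Lemma \ref{lem:delta}, applied to the contractible
loop $t\mapsto u(s,t-\theta_i)$, gives $\int|\partial_su(s,t)|^2dt\geq\delta^2$ for all these $s$.
\end{proof}

\subsection{Depth estimate at the marked points}

As in \cite{BG}, the length of holomorphic pieces is controlled by Gromov's
monotonicity principle \cite{Gromov,AL}. It provides $r_0,\hbar>0$, depending only on
$(M,\omega,J)$, with the following property: a non constant compact connected $J$-holomorphic curve in $\Mt$
that passes through a point $x$, and has no boundary in the open ball $B(x,r_0)$, has area at
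least $\hbar$ in this ball. Let
$$
A=2r_0/\hbar .
$$

\begin{lemma}\label{lem:monotonicity}
Consider a $J$-holomorphic disc in $\Mt$ with trees of $J$-holomorphic spheres attached, of total
area $E$. Every point of its image is within distance $r_0+AE$ of the image of its boundary.
\end{lemma}

\begin{proof}
Let a point of the image be at distance $d$ from the image of the boundary. By connectedness, the image
contains a point at distance $(2i-1)r_0$ for each integer $i$ with $1\leq i\leq(d+r_0)/2r_0$. Each of
these points lies on a non constant component. The open balls of radius $r_0$ around them are disjoint
and miss the boundary. Hence $E\geq\hbar(d-r_0)/2r_0$.
\end{proof}

The next lemma is the key estimate. Notice the factor $1/k$.

\begin{lemma}\label{lem:depth}
There is a constant $C$, independent of $\ell$, such that every $u\in\M_1$ satisfies
$$
F(\eval(u))\geq\Big(1-\frac{A\Vert\alpha\Vert}{k}\Big)E(u)-C\big(\sqrt{E(u)}+1\big).
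$$
If $J$ is integrable and $\alpha$ is harmonic, this holds with $A$ replaced by $0$.
\end{lemma}

\begin{proof}
Write $E=E(u)$, and let $C$ stand for various constants that may depend on $k$, $N$, $\alpha$ and $H$, but not on $u$ or $\ell$. On
$A_\pm$ we have $|\partial_tu|\leq|\partial_su|+\Vert\alpha\Vert$, so the differential of $f\circ u$ has $L^2$ norm at most
$C(\sqrt E+1)$. Since $m_\pm$ is the mean of $f\circ u$ for a fixed bounded probability density, the
Poincar\'e inequality gives
$$
\Vert f\circ u-m_\pm\Vert_{W^{1,2}(A_\pm)}\leq C(\sqrt E+1).
$$
By Fubini's theorem, a bound of the same form holds for the $W^{1,2}$ norm on the circle of radius $r$
around $z_i^\pm$, for a set of radii $r\in[\frac1{6k},\frac1{3k}]$ of positive measure.
Choose such a circle on which no sphere is attached, and let $D_i^\pm$ be the disc it
bounds. On a circle, the $W^{1,2}$ norm controls the supremum, so
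\begin{equation}\label{eq:circle}
|f\circ u-m_\pm|\leq C(\sqrt E+1)\quad\text{on }\partial D_i^\pm .
\end{equation}

The $2k$ discs $D_i^\pm$ are pairwise disjoint, and $u$ is $J$-holomorphic on them. If $E_i^\pm$
is the area of $u|_{D_i^\pm}$ together with the spheres attached to it, we thus have
$\sum_{i,\pm}E_i^\pm\leq E$. Lemma \ref{lem:monotonicity} and \eqref{eq:circle} give
\begin{equation}\label{eq:point}
|f(x_i^\pm)-m_\pm|\leq A\Vert\alpha\Vert E_i^\pm+C(\sqrt E+1).
\end{equation}
Summing and dividing by $k$, we find
$$
F(\eval(u))\geq m_--m_+-\frac{A\Vert\alpha\Vert}{k}E-C(\sqrt E+1),
$$
and lemma \ref{lem:average} concludes.

If $J$ is integrable and $\alpha$ is harmonic, then $f$ is pluriharmonic. It is therefore constant on the spheres and
$f\circ u$ is harmonic on $D_i^\pm$. By the maximum principle, \eqref{eq:circle} implies \eqref{eq:point} without its first
term.
\end{proof}

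Call $k$ \emph{admissible} if $k>A\Vert\alpha\Vert$. When $J$ is integrable and $\alpha$ is harmonic, we call every $k$ admissible.
Lemmas \ref{lem:average} and \ref{lem:depth} yield the following.

\begin{proposition}\label{prop:deep}
Let $k$ be admissible. For all $N$ and $a$, we have $\eval(\M_1)\subset W_a$ when $\ell$ is large
enough.\qed
\end{proposition}

\section{Novikov homology for arbitrary flux}

\subsection{Evaluation}

If $\M$ were a manifold, it would be a cobordism from $L\times M$ to a cycle in $W_a$. The two
results below give the same conclusion in general. We write $MU_*$ for complex bordism.

A \emph{stably complex derived orbifold} is an orbifold $\mathcal{U}$, possibly with boundary,
with a vector bundle $\mathcal{E}$, a section $\mathfrak{s}$ of $\mathcal{E}$ and a stable complex structure on
$T\mathcal{U}-\mathcal{E}$. It is called compact when $\mathfrak{s}^{-1}(0)$ is.

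\begin{theorem}[Abouzaid--McLean--Smith \cite{AMS1,AMS2}, Hirschi--Swaminathan \cite{HS}]\label{thm:charts}
Let $(J_\lambda)_{\lambda\in[0,1]}$ be a smooth path of tame almost complex structures on a closed symplectic
manifold. The parametrized space of stable marked curves of genus $0$ in a given class is the zero set of a compact
stably complex derived orbifold of the expected dimension, whose boundary lies over $\lambda=0,1$. This derived orbifold is the quotient of a
global Kuranishi chart by a compact Lie group $\Gamma$. Near a regular curve without
automorphisms, it has no isotropy and its section is topologically transverse to zero.
\end{theorem}

A summary of this construction is given in \cite[\S9]{AB}.

\begin{theorem}[Abouzaid--Bai {\cite[\S1.3]{AB}}]\label{thm:splitting}
The tautological map from $MU_*$ to the bordism theory of compact stably complex derived
orbifolds has a left inverse, as a natural transformation of homology theories of topological spaces.
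\end{theorem}

By a \emph{fundamental class} of a closed connected oriented manifold, we mean a complex bordism class of top degree
whose image generates the top integral homology group. Such a class gives Poincar\'e duality for
every $MU$-module spectrum.

\begin{proposition}\label{prop:bordism}
Let $k$ be admissible. For all $N$ and $a$, there is a fundamental class $z\in MU_*(L\times M)$ whose
image in $MU_*(W,W_a)$ is zero.
\end{proposition}

\begin{proof}
Choose $\ell$ as in proposition \ref{prop:deep} and apply theorem \ref{thm:charts} to $\N$. In
\cite{HS}, the chart with marked points is pulled back from the one without, along the forgetful
map between moduli spaces of rational curves in a projective space. So $C_k$ acts on it
by relabelling, and this action commutes with $\Gamma$ and preserves the stable complex structure. The
smooth structure comes from equivariant smoothing theory \cite[\S4.2]{AMS1}, which
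works for any compact Lie group; we apply it to $\Gamma\times C_k$. This presents $\N/C_k$ as the zero set of a stably complex
derived orbifold $(\mathcal{U},\mathcal{E},\mathfrak{s})$.

The submanifold $L$ lies in the free part of $B^{(2k)}/C_k$. Its normal bundle is stably
complex, because $B^{(2k)}$ is complex and $L$ is stably complex. Near $\M$, the map $\N/C_k\to B^{(2k)}/C_k$ takes
values in a tubular neighbourhood of $L$. Since manifolds are absolute neighbourhood retracts, this map and
the evaluation map to $W$ extend to a neighbourhood of $\M$ in $\mathcal{U}$. Restrict to that neighbourhood, add
the normal bundle of $L$ to $\mathcal{E}$, and add the normal coordinate to $\mathfrak{s}$. We obtain a compact stably
complex derived orbifold with zero set $\M$, equipped with a map to $W$. After shrinking it, its boundary over
$\lambda=1$ maps to $W_a$.

Over $\lambda=0$, the curves are embedded spheres with holomorphically trivial normal bundle. They are regular and have no
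automorphisms. Their marked points move freely in $B^{(2k)}$, so the constraint is transverse as well. This boundary is therefore
a derived manifold with transverse zero set $L\times M$. It defines a fundamental class $z$ of
$L\times M$, which by construction vanishes in the derived orbifold bordism group of $(W,W_a)$. By theorem
\ref{thm:splitting}, it vanishes in $MU_*(W,W_a)$.
\end{proof}

\subsection{An Euler class}

Let $p$ be a prime and $k=p^r$, with $r\geq1$. Let $x\in MU^2(\CP^N)$ be the Euler class of the tautological
line bundle, and $[i](x)$ that of its $i$-th power, which is the $i$-series of the formal group law. Consider the class
$$
e(x)=\prod_{i=1}^{k-1}\big([i](x)\big)^{2n}.
$$
We need a cohomology theory, close to $H\F_p$, in which the pullback of $e$ to $L$ is not zero. When $k=p$ one
can use $H\F_p$ itself, since $e=x^{2n(p-1)}$ there. This already covers all large primes, and suffices for proposition
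\ref{prop:pi1}. For higher powers of $p$, ordinary cohomology fails, and we use formal groups, an idea
that goes back to tom Dieck \cite{tD}.

Let $\E=P(q)$ be the spectrum of Johnson and Wilson \cite{JW}, where $q$ is fixed so that
$2(p^q-1)>2n+1$. It is an $MU$-module spectrum, whose coefficients form the quotient ring
$$
\E_*=\F_p[v_q,v_{q+1},\dots],\qquad |v_i|=2(p^i-1),
$$
of $MU_*$. Over this ring, the lowest term of $[p](x)$ is $v_qx^{p^q}$. Modulo $v_q$, it is
$v_{q+1}x^{p^{q+1}}$.

\begin{lemma}\label{lem:Euler}
For $N$ large enough, the image of $e$ in $\E^*(L)$ is not zero.
\end{lemma}

\begin{proof}
Map $\E_*$ to $\F_p[[y]]$ by $v_q\mapsto y$, $v_{q+1}\mapsto1$ and $v_i\mapsto0$ for $i>q+1$. Let $\mathfrak{m}$ be
the open unit disc in an algebraic closure of $\F_p((y))$. The formal group law makes $\mathfrak{m}$ a group. By
Weierstrass preparation, for every $\zeta\in\mathfrak{m}$ the equation $[p](x)=\zeta$ has $p^{q+1}$
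solutions in $\mathfrak{m}$, counted with multiplicity. For $\zeta=0$, the solution $x=0$ has multiplicity $p^q$
only. So the group $\mathfrak{m}$ is $p$-divisible and has an element of order $p$. It then has an element $\zeta$ of
order exactly $k$, and $e(\zeta)\neq0$.

The lens space $L$ is the circle bundle of the $k$-th power of the tautological bundle. By the Gysin sequence,
if $e$ vanishes in $\E^*(L)$, then $e(x)$ belongs to the ideal of $\E_*[[x]]$ generated by $[k](x)$ and
$x^{N+1}$. Evaluating at $\zeta$ gives $|e(\zeta)|\leq|\zeta|^{N+1}$, which is false for large $N$.
\end{proof}

\subsection{From $2k$ points back to two}

Let $Y=(\Mt\times\Mt)/\pi$, let $Y_a\subset Y$ be the open set where $f(x^-)-f(x^+)>a$, and let
$\Delta:M\to Y$ be the diagonal. Repeating each of the two points $k$ times gives a closed embedding
$\iota:L\times Y\to W$. We have $\iota^{-1}(W_a)=L\times Y_a$, and $\eval=\iota\circ(\id\times\Delta)$ on $\M_0$.

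\begin{proposition}\label{prop:diagonal}
For every prime $p$ and every $a$, the class $\Delta_*[M]$ vanishes in $H_{2n}(Y,Y_a;\F_p)$. If
$k=1$ is admissible, it vanishes in $H_{2n}(Y,Y_a;\Z)$.
\end{proposition}

\begin{proof}
For $k=1$ and $N=0$ we have $(W,W_a)=\S^1\times(Y,Y_a)$, so the second assertion follows from proposition
\ref{prop:bordism} and the K\"unneth formula.

For the first one, choose an admissible $k=p^r$, then $N$ as in lemma \ref{lem:Euler}, then $z$ as in proposition \ref{prop:bordism}. Suppose that
$\Delta_*[M]\neq0$, and pick $c\in H^{2n}(Y,Y_a;\F_p)$ taking the value $1$ on it. The manifold $Y$ has dimension
$4n$, and $\E_i=0$ for $0<i\leq2n+1$. By the Atiyah--Hirzebruch spectral sequence,
$$
\E^{2n}(Y,Y_a)=H^{2n}(Y,Y_a;\F_p)\qquad\text{and}\qquad\E^{2n}(M)=H^{2n}(M;\F_p).
$$
So $c$ can be viewed as a class in $\E$-cohomology, and $\Delta^*c$ is the image of the class
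$\eta\in MU^{2n}(M)$ dual to a point.

The structure $J$ makes the normal bundle of $\iota$ a complex bundle. Over $L\times\{\text{point}\}$, it is associated to $2n$
copies of the sum of the non trivial characters of $C_k$, so its Euler class there is $e$. The Thom isomorphism
and excision give a class
$$
\hat c=\iota_!(1\times c)\in\E^*(W,W_a).
$$
Its pullback to $L\times M$ is the product of $1\times\eta$ and of the Euler class of the normal bundle. Since $\eta$ is
supported in a ball, this product is $e\times\eta$.

Now cap this pullback with $z$ and project to $L$. The result is $e\cap z_L\in\E_*(L)$, where $z_L$, the
projection of $(1\times\eta)\cap z$, is a fundamental class of $L$. By lemma \ref{lem:Euler} and Poincar\'e duality,
it is not zero. But the projection to $L$ is defined on all of $W$. The same element is therefore obtained by capping
$\hat c$ with the image of $z$ in $MU_*(W,W_a)$ and projecting to $L$. That image is zero, a contradiction.
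\end{proof}

\subsection{Proof of theorem \ref{thm:A} and proposition \ref{prop:pi1}}

Let $C_*$ be the complex of finite simplicial chains of $\Mt$ over $\K$. The height of a simplex is that of its barycentre. We
use Poincar\'e duality to reach the classical criterion for the vanishing of Novikov homology
\cite{Sikorav,BR}.

\begin{lemma}\label{lem:push}
If $\Delta_*[M]$ vanishes in $H_{2n}(Y,Y_a;\K)$ for all $a$, there are $\pi$-equivariant maps
$\Phi:C_*\to C_*$ and $P:C_*\to C_{*+1}$ such that $\id-\Phi=\partial P+P\partial$ and $\Phi$ lowers heights by at
least $1$.
\end{lemma}

\begin{proof}
Let $C_c^*$ be the complex of finitely supported cochains. Both $C_*$ and $C_c^*$ are free of finite rank over
$\K[\pi]$, so any equivariant map between them changes heights by a bounded amount. Give $Y$ the product cell structure. A
cellular $2n$-cycle $\gamma$ of $Y$ lifts to an invariant chain $\sum n_{\sigma\sigma'}\,\sigma\times\sigma'$, and the slant product
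$$
D_\gamma:C_c^{2n-*}\to C_*,\qquad\varphi\mapsto\sum\pm n_{\sigma\sigma'}\,\varphi(\sigma)\,\sigma'
$$
is an equivariant chain map. Homologous cycles give equivariantly homotopic maps. If $\gamma$ represents
$\Delta_*[M]$, then $D_\gamma$ is the cap product with $[M]$, which is an equivariant homotopy equivalence
\cite[theorem 2.1]{Wall2}. Fix a homotopy inverse $D'$. It raises heights by at most some $c_1$.

By assumption, $\Delta_*[M]$ is represented by a singular cycle in $Y_a$. It is then represented by a cellular cycle $\gamma$ in
$Y_{a-c_0}$, where $c_0$ depends only on the triangulation. The map $\Phi=D_\gamma D'$ is homotopic to the identity
and lowers heights by at least $a-c_0-c_1$. Take $a=c_0+c_1+1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:A}]
By proposition \ref{prop:diagonal}, lemma \ref{lem:push} applies to $\K=\F_p$. It applies to $\K=\Z$ when $k=1$ is admissible. This is
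the case if the flux has a representative with $A\Vert\alpha\Vert<1$. It is also the case if $\omega$ is K\"ahler, on taking $J$ integrable and
$\alpha$ harmonic.

The maps $\Phi$ and $P$ extend to the complex that defines $HN_*$. On that complex,
$\id-\Phi$ is null-homotopic and has the inverse $\sum_{i\geq0}\Phi^i$. So the complex is acyclic. The swap
of the two factors of $Y$ fixes $\Delta$ and has the effect of changing $f$ into $-f$, so the same holds for $-[\alpha]$.
\end{proof}

Notice that $[\alpha]\neq0$, since otherwise $HN_0=H_0(\Mt;\F_p)\neq0$. Moreover, by lemma \ref{lem:delta}, the absence of
contractible orbits survives a $C^0$-small change of the closed form $\alpha$. Hence:
\begin{equation}\label{eq:rational}
\parbox{.82\textwidth}{\itshape if some symplectic isotopy has no contractible orbit, then there is one whose flux is
in addition rational and non zero.}
\end{equation}

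\begin{proof}[Proof of proposition \ref{prop:pi1}]
Apply lemma \ref{lem:push} over some $\F_p$. Let $x,y$ be vertices of $\Mt$ of height at most $h$, and
let $\gamma$ be a $1$-chain with boundary $x-y$. For every $m$,
$$
x-y=\partial\Big(\Phi^m\gamma+\sum_{0\leq i<m}P\Phi^i(x-y)\Big).
$$
For large $m$, the chain in brackets lies below $h$ plus a fixed constant. So there is a constant
$c$ such that, for all $h$, any two points of $\{f\leq h\}\subset\Mt$ can be joined by a path in $\{f\leq h+c\}$.
The same holds for $-f$. This is the connectivity criterion for $\pm[\alpha]\in\Sigma^1(\pi)$
\cite{BNS,BR}.

Let $M'$ be an integration cover. Its Novikov fundamental group is the inverse limit, as $h\to-\infty$, of the groups
$\pi_1(M'/\{f\leq h\})$, and we may restrict to regular values $h$. Such a group is generated by the paths with both ends in $\{f\leq h\}$. Lift one of them to $\Mt$, and join its ends inside
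$\{f\leq h+c\}$. The two paths are homotopic because $\Mt$ is simply connected. Hence the map
from level $h$ to any level above $h+c$ is trivial, and so is the inverse limit.

Finally, by \eqref{eq:rational}, some non zero rational class lies in $\Sigma^1(\pi)$ together with its opposite. The kernel of
such a class is finitely generated \cite[theorem B1]{BNS}.
\end{proof}

\section{From symplectic to Hamiltonian isotopies}

In this section, the group of periods of $\alpha$ is $\kappa\Z$ with $\kappa>0$. We view $f$ as a proper function on
$M_\infty$, and let $g$ be the deck transformation with $f\circ g=f+\kappa$. We assume that the contractible
orbits of $(\phi_t)$ are non degenerate, and denote their number by $\nu\geq0$.

\subsection{Folding the Hamiltonian}

On $M_\infty$, consider $G^+_t=f+H_t$ and $G^-_t=-G^+_{-t}$. Time reversal exchanges their orbits. Choose a
Hamiltonian $V$ on $\S^1\times M_\infty$ that equals $G^-$ on $\{f\leq-1\}$ and $G^+$ on $\{f\geq1\}$. Choose $V'$
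in the same way, with $G^+$ and $G^-$ exchanged. For a generic choice, the contractible orbits of $V$ and $V'$ that
meet $\{|f|<1\}$ are non degenerate. The other ones are non degenerate by assumption.

For a large integer $d$, let $\tau=g^{2d}$, and let $Q$ be the $\tau$-invariant Hamiltonian such that
$$
Q=\begin{cases}
V&\text{on }\{|f|\leq d\kappa-1\},\\
V'\circ g^{-d}+d\kappa&\text{on }\{|f-d\kappa|\leq d\kappa-1\}.
\end{cases}
$$
These conditions are consistent: they give $G^+$ for $1\leq f\leq d\kappa-1$, and $G^-+2d\kappa$ for
$d\kappa+1\leq f\leq2d\kappa-1$. So $Q$ is a Hamiltonian on the closed manifold $M_{2d}=M_\infty/\tau$. We call the heights in
$d\kappa\Z$ the \emph{folds}.

\begin{lemma}\label{lem:fold}
There is a constant $c$ such that, for all large $d$:
\begin{enumerate}
\item $\Vert X_Q\Vert\leq c$ and $\Vert Q-Q\circ g^{\pm1}\Vert\leq c$;
\item on each band of heights at distance more than $c$ from the folds, $Q$ and $Q\circ g^{\pm1}$ have the same vector
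field, which is that of $G^+$ or that of $G^-$;
\item the contractible orbits of $Q$ in $M_{2d}$ are non degenerate, and there are at most $2d\nu+c$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
The differentials of $V$ and $V'$ are bounded, and $g$ moves points by a bounded distance. This proves the first point. The second one is clear from the
definition.

By the first point, orbits have bounded length. Those which come within height $1$ of a fold are thus, up to
translation, orbits of $V$ or $V'$ in a fixed compact set. There are finitely many of them. The other ones are orbits of $G^+$ or
$G^-$ between two consecutive folds, where each orbit in $M$ has at most $d$ lifts.
\end{proof}

\subsection{Energy/depth estimate between the folds}

Use the lift of $J$, and a monotone linear homotopy from $Q\circ g^{-1}$ to $Q$. A \emph{continuation trajectory} is a
chain of cylinders between contractible orbits, possibly with holomorphic spheres attached: Floer cylinders for
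$Q\circ g^{-1}$, then one continuation cylinder, then Floer cylinders for $Q$. Let $E(u)$ be its total energy, and $a(u)$ the drop
of action from its first orbit to its last one. The usual energy identity and lemma \ref{lem:fold} give
\begin{equation}\label{eq:action}
a(u)\geq E(u)-c .
\end{equation}

Let $c'=c+(c+1)\Vert\alpha\Vert$. We say that a loop in $M_\infty$ is \emph{near} a fold if its mean height is within $c'$ of
that fold.

\begin{lemma}\label{lem:crossing}
Suppose that $\nu=0$. Every contractible orbit of $Q$ or $Q\circ g^{-1}$ in $M_\infty$ is near a fold. If the two
ends of a continuation trajectory $u$ in $M_\infty$ are near distinct folds, then
$$
E(u)\geq E_d:=\frac{\delta\,(d\kappa-2c')}{\Vert\alpha\Vert}.
$$
\end{lemma}

\begin{proof}
Let $X'$ be the vector field of one of the Hamiltonians in the homotopy, and $x$ a contractible loop that is near no fold. We
claim that $\Vert\dot x-X'(x)\Vert_{L^2}\geq\delta$. This is clear if the norm exceeds $1$. Otherwise $x$ has length at most
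$c+1$, so it lies in one of the bands of lemma \ref{lem:fold}. Lemma \ref{lem:delta} then applies to $x$ or to its time
reversal. The claim implies the first assertion.

Let $m(s)=\int f(u(s,t))\,dt$. This mean height varies continuously along the chain of cylinders, and
$|m'(s)|\leq\Vert\alpha\Vert\,\Vert\partial_su(s,\cdot)\Vert_{L^2}$. Whenever $u(s,\cdot)$ is near no fold, the claim gives
$$
\Vert\partial_su(s,\cdot)\Vert_{L^2}^2\geq\delta\,\Vert\partial_su(s,\cdot)\Vert_{L^2}\geq\frac{\delta\,|m'(s)|}{\Vert\alpha\Vert}.
$$
On this set of parameters, $m$ sweeps an interval of length $d\kappa-2c'$. Integration gives the result.
\end{proof}

\subsection{Floer complexes}

Let $Z$ be a closed symplectic manifold, and $\W$ a local system on $Z$ of free modules of finite rank over a commutative ring
$\mathcal{R}$. For an $\mathcal{R}$-module $K$, write $K((T))$ for the module of series $\sum k_iT^{a_i}$ with $k_i\in K$
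and real exponents $a_i\to+\infty$. Let $\Lambda=\mathcal{R}((T))$. The Morse complex of $Z$ with coefficients in $\W\otimes\Lambda$ has homology $H_*(Z;\W)((T))$.

\begin{theorem}[Bai--Xu {\cite{BX1}, \cite[\S1.1]{BX2}}]\label{thm:Floer}
To a non degenerate Hamiltonian $Q$ on $Z$ and auxiliary choices, one associates a complex of $\Lambda$-modules
$CF(Q)=\bigoplus_x\W_{x(0)}\otimes\Lambda$, the sum being over the contractible orbits, and an injective $\Lambda$-linear map
$$
\PSS:H_*(Z;\W)((T))\longrightarrow HF(Q).
$$
A homotopy of Hamiltonians gives a $\Lambda$-linear chain map, which commutes with $\PSS$ in homology. This chain map is a sum of terms, each of which is an integer
multiple of $T^{a(u)}$ times the parallel transport along $u(\cdot,0)$, for some continuation trajectory $u$.
\end{theorem}

In \cite{BX1,BX2} this is stated for $\W=\Z$, with capped orbits as generators. Here a capped orbit of action $a$ is written $T^{-a}x$.
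The twisted version uses the same charts and perturbations, in the way Ono and Pajitnov \cite{OP} treat the weakly monotone case.
Indeed, each configuration determines a homotopy class of paths, by following its flow lines and the lines $t=0$ of its cylinders.
This class is locally constant, because spheres are simply connected, and it concatenates at breakings. So every moduli space and its thickening
split into open and closed pieces indexed by these classes. Each identity comes from the boundary of one dimensional
moduli spaces, and thus holds class by class. In particular, the composite of $\PSS$ with the reverse map is still homotopic to the identity plus terms of positive order in $T$,
which gives injectivity.

\subsection{Proof of theorem \ref{thm:B} and of propositions \ref{prop:fibration} and \ref{prop:count}}

\begin{proof}[Proof of theorem \ref{thm:B}]
Here $\nu=0$. Let $r$ be the rank of $\V$, and $\mathcal{R}=S[\tau,\tau^{-1}]$. Let $\W$ be the local system on $M_{2d}$ whose fibre at
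a point is the direct sum of the fibres of $\V$ at its preimages in $M_\infty$. It is free of rank $r$ over $\mathcal{R}$, and
$$
H_*(M_{2d};\W)=H_*(M_\infty;\V)=:K .
$$
The deck transformation $g$ acts symplectically on $M_{2d}$ and $\mathcal{R}$-linearly on $\W$. Take Morse data lifted from $M$, so that they are $g$-invariant.
Transporting all the other choices by $g$ gives an isomorphism $CF(Q)\to CF(Q\circ g^{-1})$. Compose it with the
continuation map. We get a $\Lambda$-linear chain map $\mu:CF(Q)\to CF(Q)$ such that, in homology,
\begin{equation}\label{eq:mu}
\mu\circ\PSS=\PSS\circ g .
\end{equation}

By lemma \ref{lem:crossing}, each contractible orbit of $Q$ has a lift $x_i$ to $M_\infty$ near the fold $0$ or the fold $d\kappa$. Bases of
$\V$ at the points $x_i(0)$ give a basis of $CF(Q)$ over $\Lambda$. By lemma \ref{lem:fold}, it has $D\leq cr$ elements. In this basis,
the entries of $\mu$ are sums of terms
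$$
s\,\tau^jT^{a(u)},\qquad s\in S,\ j\in\Z,
$$
where $u$ is a continuation trajectory in $M_\infty$ from some $gx_i$ to some $\tau^jx_{i'}$. For large $d$, the orbit $gx_i$ is near the same fold as $x_i$. If
$j\neq0$, the orbit $\tau^jx_{i'}$ is near a fold other than $0$ and $d\kappa$. So \eqref{eq:action} and lemma \ref{lem:crossing} give
$$
a(u)\geq-c\ \text{ always},\qquad a(u)\geq E_d-c\ \text{ if }j\neq0 .
$$
Fix $d$ so large that $E_d>c^2r$, and expand the characteristic polynomial in powers of $T$:
$$
\det(y-\mu)=\sum_aP_a(y)\,T^a,\qquad P_a\in\mathcal{R}[y].
$$
A product of at most $D$ terms, one of which has $j\neq0$, has an exponent at least $E_d-Dc>0$. Hence $P_0$ belongs
to $S[y]$. It is monic of degree $D$.

By the Cayley--Hamilton theorem, $\sum_aP_a(\mu)T^a=0$. By \eqref{eq:mu} and the injectivity of $\PSS$, we get
$\sum_a(P_a(g)v)\,T^a=0$ in $K((T))$ for every $v\in K$. The coefficient of $T^0$ reads $P_0(g)v=0$.

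So $K$ is annihilated by a monic polynomial in $g$ with coefficients in $S$. Lemma \ref{lem:fold} is symmetric in $g$ and $g^{-1}$, so the same argument
shows that $K$ is annihilated by a monic polynomial in $g^{-1}$. Since $S$ is Noetherian, $K$ is finitely generated over $S[g,g^{-1}]$. It is therefore finitely generated over $S$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:fibration}]
If $M$ fibres over the circle, it carries a symplectic vector field without zeros. Its flow has no fixed points for
small positive times.

Conversely, suppose that some element of $\mathrm{Symp}_0(M,\omega)$ has no fixed point. By \eqref{eq:rational}, there is an isotopy to which theorem \ref{thm:B} applies. Write
$\pi=\pi'\times\Z$ with $\pi'=\pi_1(M_\infty)$. Take $S=\Z[\pi']$, and let $\V$ be the rank one local system given by the
projection $\pi\to\pi'$. The theorem says that $H_*(\Mt;\Z)$ is finitely generated over the Noetherian ring $\Z[\pi']$.
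As $\pi'$ is finitely presented and $M_\infty$ is finite dimensional, $M_\infty$ is finitely dominated \cite{Wall1}.

By the fibring theorem of Farrell \cite{Farrell}, in the form given by Siebenmann \cite{Siebenmann}, a closed manifold of dimension at least $6$ with a
connected, finitely dominated infinite cyclic cover fibres over the circle provided an obstruction in the Whitehead group $\mathrm{Wh}(\pi)$ vanishes.
This group is trivial when $\pi$ is free abelian \cite{BHS}.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:count}]
Let $\F$ be a field and $\Pi=\pi/\ker[\alpha]$. The sum $b$ of the Novikov Betti numbers is the rank over $\F[\Pi]$ of the homology of the cover with group $\Pi$. If
$[\alpha]=0$, the statement is the Arnold conjecture over $\F$. It was proved in \cite{ABl}, and follows also from theorem \ref{thm:Floer}.

Otherwise, replace $\alpha$ by a $C^1$-close form whose class is rational, non zero, and factors through $\Pi$. By non degeneracy, the number
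$\nu$ does not change. The number $b$ does not decrease, since the ranks of the boundary maps can only drop under specialization. We may thus assume
that the periods are cyclic.

The module $H_*(M_\infty;\F)$ has a free summand of rank $b$ over $\F[g,g^{-1}]$. By the Wang sequence, its quotient by
$\tau-1$ injects into $H_*(M_{2d};\F)$. The Arnold conjecture for $Q$ and lemma \ref{lem:fold} then give
$$
2d\,b\leq\dim H_*(M_{2d};\F)\leq2d\,\nu+c .
$$
Letting $d$ tend to infinity, we obtain $\nu\geq b$.
\end{proof}

\end{document}
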